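# Selection of self-similar solutions by Kac-like particle systems: the Brunet–Derrida correction to second order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kac-like kinetic equations have a continuum of self-similar solutions. For nonnegative collision coefficients, we determine which one is chosen by the underlying system of $K$ particles when time tends to infinity before $K$. The selected index $\gamma$ minimizes the spectral function $\mu$ on $(0,1]$. When $\gamma<1$, the rescaled empirical measure approaches the critical self-similar solution, and the system grows at the exponential rate
$$\mu(\gamma)-\frac{\pi^2\gamma^2\mu''(\gamma)}{2(\log K+3\log\log K+O(1))^2}.$$
The expansion holds for a general class of branching random walks with saturation. In particular, it proves the second-order speed correction conjectured by Brunet, Derrida, Mueller and Munier for the branching random walk with selection.

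## 1. Introduction

Consider $K$ particles with states $x_1,\dots,x_K\ge0$, and let $M$ be a random $N\times N$ matrix with nonnegative entries. At rate $K/N$, an ordered $N$-tuple $(i_1,\dots,i_N)$ of distinct labels is drawn uniformly, together with an independent copy of $M$. The chosen particles then take the new states
$$x'_{i_k}=\sum_{l=1}^N M_{kl}\,x_{i_l}\qquad(k=1,\dots,N).\tag{1.1}$$
On bounded time intervals, as $K\to\infty$, the Laplace transform of the empirical measure follows the kinetic equation
$$\partial_t\phi(t,\xi)+\phi(t,\xi)=\mathbb E\prod_{l=1}^N\phi(t,A_l\xi),\tag{1.2}$$
where $(A_1,\dots,A_N)$ is a uniformly chosen row of $M$.

The self-similar solutions of (1.2) were studied by Bobylev, Cercignani and Gamba [7] and by Bassetti and Ladelli [2]. They are governed by
$$\mathcal S(s):=\mathbb E\sum_{l:A_l>0}A_l^s-1,\qquad \mu(s):=\frac{\mathcal S(s)}s .$$
For each $s\in(0,1]$ with $\mu'(s)<0$ there is a self-similar solution on $\mathbb R^+$ with scale $e^{\mu(s)t}$. By [2], it attracts the data in the domain of normal attraction of the positive $s$-stable law, or the data with finite mean if $s=1$.

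These results do not say what a finite system does in the long run, because the approximation by (1.2) is not uniform in time. Our aim is to find the growth rate and the profile of the finite system.

The difficult case is $\mu'(1)>0$. There the solutions with finite mean degenerate when rescaled by their mean [2, Theorem 2.3], and the growth of the system is driven by its few largest particles. An example is the wealth exchange
$$x_1'=(1-a)\theta_1x_1+ax_2,\qquad x_2'=ax_1+(1-a)\theta_2x_2,$$
with $0<a<1$ and mean-one lognormal returns $\theta_i$ of large variance; compare [18]. On the logarithmic scale such a system is a noisy travelling front, and its growth rate falls under the conjectures of [9, 10].

Section 2 states the results. Section 3 places (1.1) in a general class of branching walks with saturation. Section 4 states the limit theorems on which the results rest, and Section 5 contains the proofs.

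## 2. Main results

For the system (1.1) we assume the following.

**(H)** Almost surely, every row and every column of $M$ has a positive entry. Moreover $\mathcal S(0)>0$, and $\mathcal S$ is finite in a neighbourhood of $[0,1]$.

The function $s^2\mu'(s)=s\mathcal S'(s)-\mathcal S(s)$ is negative at $0$, and is either constant or strictly increasing. Hence $\mu$ has a unique minimizer $\gamma$ on $(0,1]$, and $\gamma<1$ exactly when $\mu'(1)>0$. If $\mu'(1)\ge0$, then $\gamma\mathcal S'(\gamma)=\mathcal S(\gamma)$ and $\mathcal S''(\gamma)=\gamma\mu''(\gamma)>0$.

The initial states are arbitrary positive numbers, and may depend on $K$. We write $L=L_K$ for the large root of
$$e^L=KL^3,\qquad\text{so that}\qquad L=\log K+3\log\log K+o(1).$$

### 2.1. The growth rate

By the Furstenberg–Kesten theorem, the limit
$$\lambda_K:=\lim_{t\to\infty}\frac1t\log\sum_{i=1}^Kx_i(t)$$
exists almost surely. It is deterministic and does not depend on the initial state.

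**Theorem 2.1.** *Under (H), $\lambda_K\to\mu(\gamma)$. More precisely:*

*(i) If $\mu'(1)>0$, then*
$$\lambda_K=\mu(\gamma)-\frac{\pi^2\gamma\,\mathcal S''(\gamma)}{2(\log K+3\log\log K)^2}+O\Big(\frac1{\log^3K}\Big).$$

*(ii) If $\mu'(1)=0$, then $0\le\mu(1)-\lambda_K\le C/\log^2K$.*

*(iii) If $\mu'(1)<0$, then $0\le\mu(1)-\lambda_K\le C_qK^{1-q}$ for every $q\in(1,2]$ with $\mu(q)<\mu(1)$.*

The same proof applies to the branching random walk with selection. At each step, every particle is replaced by children whose displacements are an independent copy of a point process $\Xi$, and the $K$ rightmost children are kept. Put $\Lambda(\theta):=\log\mathbb E\sum_{\chi\in\Xi}e^{\theta\chi}$.

**Theorem 2.2.** *Suppose that the number of points of $\Xi$ is bounded and at least two. Suppose that $\theta_*\Lambda'(\theta_*)=\Lambda(\theta_*)$ for some $\theta_*>0$, and that $\Lambda$ is finite in a neighbourhood of $[0,\theta_*]$. Then the asymptotic speed $v_K$ of the rightmost particle satisfies*
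$$v_K=\Lambda'(\theta_*)-\frac{\pi^2\theta_*\Lambda''(\theta_*)}{2}\left(\frac1{\log^2K}-\frac{6\log\log K}{\log^3K}\right)+O\Big(\frac1{\log^3K}\Big).$$

The speed exists by subadditivity, as in [3].

### 2.2. Convergence to the selected self-similar solution

Start from a single weight equal to $1$, and replace each weight $\beta$, at rate one, by $\beta A_1,\dots,\beta A_N$. Let $\beta_j(t)$ be the positive weights at time $t$. The solution of (1.2) is
$$\phi(t,\xi)=\mathbb E\prod_j\phi(0,\beta_j(t)\xi);\tag{2.1}$$
see [2, Proposition 3.2] and [8]. Set $\zeta_j(t):=\gamma\log\beta_j(t)-\mathcal S(\gamma)t$ and
$$Z:=\lim_{n\to\infty}\sum_je^{\zeta_j(n)}\ \text{ if }\mu'(1)<0,\qquad Z:=\lim_{n\to\infty}\sum_j(-\zeta_j(n))e^{\zeta_j(n)}\ \text{ if }\mu'(1)>0 .$$
These are the additive and the derivative martingale of a branching random walk that never dies out. Under (H) the limits exist and lie in $(0,\infty)$ almost surely, and in the second case $\sum_je^{\zeta_j(n)}\to0$; see [6, 1].

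Define
$$w(\xi):=\mathbb E\exp(-c\,\xi^\gamma Z),\qquad\text{with $c$ chosen so that }w(1)=\tfrac12 .$$
By the branching property, $w(e^{\mu(\gamma)t}\xi)$ solves (1.2). For $\mu'(1)<0$ this is the finite-mean solution of [2]. For $\mu'(1)>0$ it is the critical solution at the end of the family of [2].

Let $m_t$ be determined by $K^{-1}\sum_ie^{-x_i(t)/m_t}=1/2$.

**Theorem 2.3.** *Assume (H) and $\mu'(1)\neq0$. If $\mu'(1)>0$, assume also that there is no $h>0$ such that the positive entries of $M$ lie in $e^{h\mathbb Z}$ almost surely. Then*
$$\lim_{K\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\mathbb E\sup_{\xi\ge0}\Big|\frac1K\sum_{i=1}^Ke^{-\xi x_i(t)/m_t}-w(\xi)\Big|\,dt=0 .$$

### 2.3. Comparison with previous results

For equation (1.2), the analysis of [2] was extended to the critical index in [8] and beyond it in [11]. Quantitative propagation of chaos for Kac-like systems is proved in [13, 14]. In the case $\mu'(1)>0$, these works do not treat the limit $t\to\infty$ at fixed $K$. The link between Lyapunov exponents of large sparse matrices and weighted trees goes back to Cook and Derrida [12].

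Brunet and Derrida [9] predicted the correction of order $\log^{-2}K$. Brunet, Derrida, Mueller and Munier [10] predicted the term $3\log\log K$. The closest rigorous results known to us are the following.

- Bérard and Gouéré [3] proved the first-order correction for the branching random walk with selection.
- Mueller, Mytnik and Quastel [19] proved it for the noisy Fisher–KPP equation, with an error of order $\log\log K/\log^3K$.
- Berestycki, Berestycki and Schweinsberg [4] found the length $\log K+3\log\log K$ for branching Brownian motion with absorption.
- Maillard [17] proved a Lévy limit, with the conjectured centring, for branching Brownian motion with selection. His theorem concerns times of order $\log^3K$ and prepared initial data, rather than the asymptotic speed.
- Berestycki and Tough [5] proved selection of the minimal travelling wave for that Brownian model.

To our knowledge, Theorems 2.1(i), 2.2 and 2.3 are new. The sine weights in a strip used below come from [9, 4]. We do not identify the coefficient of $\log^{-3}K$, nor the profile when $\mu'(1)=0$.

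## 3. Branching walks with saturation

A *configuration* $\mathbf z$ is a finite multiset of real numbers, and $\langle f,\mathbf z\rangle:=\sum_{z\in\mathbf z}f(z)$. We write $\mathbf y\preceq\mathbf z$ if $\mathbf y$ is obtained from $\mathbf z$ by removing points and moving points to the left.

Let $\Xi$ be a random nonempty configuration, with $\Lambda$ defined as above. Fix $\eta\in(0,1/3]$, put $\alpha:=(1+\eta)/2$, and assume
$$\Lambda(1)=\Lambda'(1)=0,\quad\sigma^2:=\Lambda''(1)>0,\quad\Lambda(-\eta)<\infty,\quad\mathbb E\langle e^{\alpha z},\Xi\rangle^2<\infty.\tag{3.1}$$
Then $\Lambda$ is finite on $[-\eta,1+\eta]$. The *free offspring* $\hat{\mathbf z}$ of $\mathbf z$ is obtained by replacing each point $z$ by an independent copy of $z+\Xi$.

For each $K$, consider a Markov chain $(\mathbf z_n)$ on the nonempty configurations with at most $K$ points. Let $\mathbf z'$ be its state after one step from $\mathbf z$. In the following conditions, $C$ depends neither on $K$ nor on $\mathbf z$.

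**(S1)** If $\mathbf y\preceq\mathbf z$, there is a coupling with $\mathbf y'\preceq\mathbf z'$.

**(S2)** There is a coupling of $\mathbf z'$ with $\hat{\mathbf z}$, and a family $\mathbf d\subset\hat{\mathbf z}$ of *discarded* children, such that $\hat{\mathbf z}\setminus\mathbf d\preceq\mathbf z'$ and
$$\mathbb E\langle e^{2\alpha z},\mathbf d\rangle\le \frac CK\langle e^{\alpha z},\mathbf z\rangle^2 .$$

**(S3)** $\mathbb P(\max\mathbf z'<\max\mathbf z-k)\le Ce^{-\eta k}$ for $k\ge0$.

**(S4)** $\mathbb E\langle f,\mathbf z'\rangle\le\mathbb E\langle f,\hat{\mathbf z}\rangle$ whenever $f\ge0$ is nondecreasing and $e^{-(1+2\eta)z}f(z)$ is nonincreasing.

**Proposition 3.1.** *(i) Under (3.1), the branching random walk with selection satisfies (S1)–(S4).*

*(ii) Assume (H) and $\mu'(1)\ge0$. For small $\eta$, the chain*
$$\mathbf z_n:=\{\gamma\log x_i(n)-\mathcal S(\gamma)n:\ x_i(n)>0\}\tag{3.2}$$
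*satisfies (3.1) and (S1)–(S3), with $\Lambda(\theta)=\mathcal S(\gamma\theta)-\theta\mathcal S(\gamma)$. If $\gamma<1$, it also satisfies (S4).*

For the profile we need two further facts about bounded time intervals.

**Lemma 3.2.** *Assume (H).*

*(i) Let $\phi$ solve (1.2) with initial datum $K^{-1}\sum_ie^{-\xi x_i(0)}$. Uniformly in $x(0)$ and $\xi\ge0$,*
$$\mathbb E\Big|K^{-1}\sum_ie^{-\xi x_i(t)}-\phi(t,\xi)\Big|^2\le C_t/K .$$

*(ii) If $\gamma<1$ and $|f|+|f'|\le e^{\alpha z}$, the chain (3.2) satisfies $\operatorname{Var}\langle f,\mathbf z'\rangle\le C\langle e^{2\alpha z},\mathbf z\rangle$.*

## 4. Some limit theorems for branching walks with saturation

From now on $K$ is large, and $c,C$ denote positive constants independent of $K$. Put
$$\varepsilon:=\frac{\pi^2\sigma^2}{2L^2}.$$
The first two results hold for every initial configuration, under (3.1).

**Proposition 4.1.** *Under (S1)–(S3), almost surely $\liminf_n n^{-1}\max\mathbf z_n\ge-\varepsilon-CL^{-3}$.*

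**Proposition 4.2.** *Under (S4), almost surely $\limsup_n n^{-1}\max\mathbf z_n\le-\varepsilon+CL^{-3}$.*

Both proofs follow the chain in a frame moving at velocity $-\varepsilon$. The frame is recentred by $O(1)$ on average once in a time of order $L^3$.

Together, the two bounds control the total effect of saturation. This in turn determines the tail of the front. For nonnegative variables $Y_n$, write
$$\overline E[Y_n]:=\limsup_{n\to\infty}\frac1n\sum_{m<n}\mathbb EY_m .$$

**Proposition 4.3.** *Let the assumptions of Theorem 2.3 hold with $\gamma<1$, and consider the chain (3.2) with any initial law. There are adapted random variables $r_n\in\mathbb R$ and $c_n\in[c,C]$, and adapted events $\mathcal G_n$ with $\lim_K\overline E[1_{\mathcal G_n^c}]=0$, such that*
$$u_n(y):=\frac1K\sum_{z\in\mathbf z_n}\big(1-\exp(-e^{(z-r_n-y)/\gamma})\big)$$
*satisfies*
$$\limsup_{K\to\infty}\overline E\big[\,|u_n(y)-c_n\,ye^{-y}|\,1_{\mathcal G_n}\big]=o(ye^{-y})\qquad(y\to\infty).$$

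## 5. Proofs

### 5.1. Proofs of Section 3

**Proof of Proposition 3.1.** (i) For (S1), give the same displacements to points of equal rank. Condition (S4) holds because $\mathbf z'\subset\hat{\mathbf z}$. Condition (S3) follows from $\Lambda(-\eta)<\infty$, since the rightmost child is kept.

For (S2), put $X:=\langle e^{\alpha z},\hat{\mathbf z}\rangle$. Every discarded child satisfies $Ke^{\alpha z}\le X$, so $\langle e^{2\alpha z},\mathbf d\rangle\le X^2/K$. Minkowski's inequality gives $\|X\|_2\le C\langle e^{\alpha z},\mathbf z\rangle$.

(ii) Consider the branching process in which an individual of weight $y$ is replaced at rate one by individuals of weights $yM_{kl}$, $k=1,\dots,N$. The column $l$ is chosen uniformly, and zero weights are dropped. Let $\Xi$ be its state at time $1$, started from weight $1$ and written in the coordinates (3.2).

The sum $Y_t$ of the $s$th powers of the weights has mean $e^{\mathcal S(s)t}Y_0$. If $\mathcal S(2s)<\infty$, applying the generator to $Y^2$ gives $\mathbb EY_t^2\le e^{Ct}Y_0^2$. This proves (3.1) for small $\eta$.

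Condition (S1) follows from the monotonicity of (1.1) and its symmetry in the labels. For (S3), start from the largest particle and follow the largest entry of its column at each collision. The logarithm of the resulting weight is compound Poisson and has a negative exponential moment.

By linearity, $x_i(1)$ is the sum of the weights of the collision paths ending at $i$. Along a path, collisions occur at rate one with uniformly chosen columns. Hence the path weights have the same mean measure as the branching process. If $(1+2\eta)\gamma\le1$, the functions in (S4) are subadditive in the variable $x$, and (S4) follows.

For (S2), we construct the branching process so that some individuals are *attached* to distinct labels. Initially each positive $x_i$ is an individual attached to $i$. Break ties between weights by labels.

- In a collision involving attached individuals, the heaviest one branches using its column of $M$. Its children are attached to the colliding labels. The other attached participants become detached and do not branch.
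- An attached individual with $r$ heavier attached individuals branches in this way at rate $1-q_r$, where $q_r\le(N-1)r/(K-1)$. At the additional rate $q_r$, let it branch independently into detached children.
- Detached individuals branch independently at rate one, into detached children.

If attachments are ignored, individuals branch one at a time, at rate one and with the correct law. So this is the branching process. The weight attached to a label $i$ never exceeds $x_i$. Let $\mathbf d$ be the individuals that are detached at time $1$.

An individual of rank $r+1$ is detached at rate $2q_r$. With $s=\alpha\gamma$, the attached weights satisfy $\sum_u r_uy_u^{2s}\le(\sum_uy_u^s)^2$. Therefore
$$\mathbb E\langle e^{2\alpha z},\mathbf d\rangle\le\frac CK\int_0^1\mathbb EY_t^2\,dt\le\frac CK\langle e^{\alpha z},\mathbf z\rangle^2.\qquad\square$$

**Proof of Lemma 3.2.** (i) This is the interaction graph argument of [14]. Trace backwards the collisions affecting two independently and uniformly chosen labels. The number of these collisions has a second moment bounded uniformly in $K$. So, outside an event of probability $C_t/K$, the two histories agree with independent copies of the tree in (2.1), whose leaves carry independent uniform labels. The first two moments of the empirical transform are thus within $C_t/K$ of $\phi$ and $\phi^2$.

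(ii) Put $s=\alpha\gamma\le1/2$. As a function of $x$, $f$ is Hölder of order $s$ with a bounded constant. A collision increases $\sum_ix_i^s$ by at most $C\|M\|^s\sum_kx_{i_k}^s$. Hence, for $t\le1$,
$$\mathbb E\Big(\sum_ix_i(t)^s\Big)^2\le C\Big(\sum_ix_i(0)^s\Big)^2,\qquad \mathbb E\sum_ix_i(t)^{2s}\le C\sum_ix_i(0)^{2s}.$$

Insert one extra collision at time $t$. It changes $x(t)$ by a vector $h$ with $\sum_i|h_i|^s\le C(1+\|M\|^s)\sum_kx_{i_k}(t)^s$. By linearity and the first bound, the conditional mean square change of $\langle f,\mathbf z'\rangle$ is at most $C(\sum_i|h_i|^s)^2$.

The Poincaré inequality for Poisson processes [16, Chapter 18] bounds the variance by the integral of this mean square change against the collision intensity. That integral is at most $C\int_0^1\mathbb E\sum_ix_i(t)^{2s}dt$, and the second bound completes the proof. $\square$

### 5.2. Proofs of Section 4

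In a frame moving at velocity $-\varepsilon$, each displacement is increased by $\varepsilon$. The mean offspring operator is then
$$Pf(z):=\mathbb E\sum_{\chi\in\Xi}f(z+\chi+\varepsilon),\qquad\text{and}\qquad Pe^{\theta z}=e^{\Lambda(\theta)+\varepsilon\theta}e^{\theta z}.$$
Let $S_n$ be the random walk with $\mathbb Ef(S_1)=\mathbb E\sum_{\chi\in\Xi}e^\chi f(\chi)$. It is centred, has variance $\sigma^2$ and has exponential moments. Moreover
$$P(e^z\psi)(z)=e^{z+\varepsilon}\,\mathbb E\psi(z+S_1+\varepsilon).\tag{5.1}$$

For an interval $I=(u,v)$, put
$$d_I(z):=\min(z-u,v-z),\qquad E_\theta(z):=e^z\big(e^{-\theta(z-u)}+e^{-\theta(v-z)}\big).$$

**Lemma 5.1.** *Let $|u|\le L$ and $|v-u-L|\le L^{1/3}$, and put $\omega=\pi/(v-u)$. There are $\vartheta=1+O(L^{-2})$ and $\kappa_I=1+O((1+|v-u-L|)L^{-3})$ such that*
$$F_I(z):=\omega^{-1}e^{\vartheta z}\sin\omega(z-u),\qquad\tilde F_I:=F_I-E_{\eta/2}$$
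*have the following properties.*

*(i) $\frac12e^zd_I\le F_I\le2e^zd_I$ on $I$. For each fixed $D$, $|\tilde F_I|\le C_DE_\eta$ on $\{d_I\le D\}$.*

*(ii) $P(F_I1_I)\ge\kappa_IF_I-L^{-9}e^z$ on $I$.*

*(iii) For each $a>0$ there is a constant $B$ such that $f\le\tilde F_I+aE_\eta$ on $\mathbb R$ implies $Pf\le\kappa_I\tilde F_I$ on $\{d_I\ge B\}$.*

**Proof.** The imaginary part of $\Lambda(\vartheta+i\omega)+\varepsilon(\vartheta+i\omega)$ equals $\omega(\Lambda'(\vartheta)+\varepsilon+O(\omega^2))$. By the intermediate value theorem, it vanishes at some $\vartheta=1+O(L^{-2})$. The real part there is $\varepsilon-\sigma^2\omega^2/2+O(L^{-4})$. Thus $PF_I=\kappa_IF_I$ with $\kappa_I$ as stated.

On $I$ we have $e^{\vartheta z}=e^z(1+O(1/L))$. Outside $I$ we have $|F_I|\le|d_I|e^{\vartheta z}\le CE_{\eta/2}$. These give (i).

The sine is nonpositive on the two adjacent intervals of the same length as $I$. Hence $F_I1_I\ge F_I-Ce^{-\eta L/4}E_\eta$. Since $PE_\eta\le CE_\eta$, this gives (ii).

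Finally, $\Lambda(1\pm\eta/2)>0$ implies $PE_{\eta/2}\ge(1+c)E_{\eta/2}$. Therefore
$$Pf\le\kappa_I\tilde F_I-\tfrac c2E_{\eta/2}+aCE_\eta .$$
On $\{d_I\ge B\}$ we have $E_\eta\le e^{-\eta B/2}E_{\eta/2}$, and (iii) follows. $\square$

Let $P_0$ be the operator $P$ with killing outside $(0,L)$. For $z\in[0,L]$ and integers $y$, put
$$\bar z:=1+\min(z,L-z),\qquad g_y(z):=e^z1_{[y,y+1)}(z),\qquad a_n:=(1+\min(n,L^2))^{-3/2}.$$
Note that $\sum_{n\le L^3}a_n\le C$.

**Lemma 5.2.** *For $n\le L^3$, $z\in(0,L)$ and $0\le y<L$,*
$$P_0^n(e^z\bar z)\le Ce^z\bar z,\qquad P_0^ng_y(z)\le Ce^z\,\bar z\,\bar y\,a_n .$$
*Suppose that $n\le3L^2$, and that the first $\lfloor n/3\rfloor$ steps are also killed outside a subinterval $I\ni z$. Then $\bar z$ may be replaced by $1+d_I(z)$ in the second bound.*

**Proof.** By Lemma 5.1(i), the positive part of $\tilde F_I$ is at most $\tilde F_I+aE_\eta$ for a constant $a$. Apply Lemma 5.1(iii) to it, with $I=(-B,L+B)$ and $B$ large. On $(0,L)$ this gives $P_0\tilde F_I\le(1+CL^{-3})\tilde F_I$, and there $\tilde F_I\asymp e^z\bar z$. The first bound follows.

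For $n\le3L^2$ we have $\varepsilon n\le C$. Use (5.1) and split the walk into three blocks of comparable length, as in [1]. We use two classical estimates for a centred walk with finite positive variance:
$$\mathbb P\big(\min_{j\le m}(\pm S_j)\ge-x\big)\le C(1+x)m^{-1/2},\qquad\sup_x\mathbb P(S_m\in[x,x+1])\le Cm^{-1/2}.$$
The first is in [15], and the second is the Kolmogorov–Rogozin inequality.

The first block must avoid the endpoint nearest to $z$. The last block, reversed in time, must avoid the endpoint nearest to $y$. Given these two blocks, the sum over the middle block must fall in a prescribed unit interval. Multiplying the three probabilities proves the second bound and its variant for $n\le3L^2$.

For larger $n$, apply this bound to the last $\lfloor L^2\rfloor$ steps, and the first bound to the others. $\square$

**Proof of Proposition 4.1.** By (S1), the chain dominates any process obtained by also removing points, or moving them to the left, at each step. We construct such a process in stages.

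*Step 1: the position of a configuration.* Put $b:=L^{1/3}$ and $Q:=e^{L-1}$. Define
$$G(z):=\begin{cases}0,&z\le b+1,\\ e^z\min(z-b-1,L-z),&b+1\le z\le L-1,\\ Q,&z\ge L-1,\end{cases}$$
and
$$R(\mathbf z):=\sup\{r:\langle G(\cdot-r),\mathbf z\rangle\ge Q\}.$$
The function $G$ is continuous and nondecreasing. So $R$ is monotone for $\preceq$, and $R(\mathbf z)\ge\max\mathbf z-L$. For $a\ge0$ we have $G(z+a)\ge\min(Q,e^aG(z)/(1+a))$. Hence, for $\theta>0$,
$$\langle G(\cdot+k),\mathbf z\rangle\ge\theta Q\quad\Longrightarrow\quad R(\mathbf z)\ge-k-C_\theta.\tag{5.2}$$

*Step 2: one stage.* Place the origin of the frame at the current value of $R$. Let $n_1:=\lfloor L^2\rfloor$ and $T:=\lfloor\delta L^3\rfloor$, where $\delta\in(0,1]$ is a small constant fixed in Step 4. Put
$$I_n:=(b,L)\ \text{ for }n\le n_1,\qquad I_n:=(0,L)\ \text{ for }n>n_1.$$

Move the points above $L-1$ down to $L-1$, and remove those below $b+1$. Each remaining point satisfies $G/2\le F_{I_0}\le2Q$. Removing further points, we obtain $\mathbf y_0\subset[b+1,L-1]$ with
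$$Q/2\le\langle F_{I_0},\mathbf y_0\rangle\le3Q .$$

Given $\mathbf y_n$, use (S2) to generate $\mathbf y_n'$, $\hat{\mathbf y}_n$ and the discarded family $\mathbf d_n$. Let $\mathbf y_{n+1}$ consist of the points of $\hat{\mathbf y}_n\setminus\mathbf d_n$ that lie in $I_{n+1}$. An empty configuration stays empty.

Letting the discarded children reproduce as well, we get $\mathbf y_n\subset\mathbf w_n$. Here $\mathbf w_n$ is the free branching walk started from $\mathbf y_0$ and killed outside the intervals $I_n$.

*Step 3: moments.* Put $W_n(y):=\langle g_y,\mathbf w_n\rangle$. For $n\le L^3$,
$$\mathbb EW_n(y)\le CQ\,\bar y\,a_n,\qquad\text{and hence}\qquad\mathbb E\langle e^{2\alpha(z-L)},\mathbf w_n\rangle\le Ca_n.\tag{5.3}$$
For $n\le3n_1$ this is the last assertion of Lemma 5.2. In particular $\mathbb E\langle e^z\bar z,\mathbf w_{n_1}\rangle\le CQ$. For larger $n$, apply the Markov property at $n_1$ and Lemma 5.2.

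Suppose that $g\ge0$ satisfies $P_0^jg(z)\le h_je^{L+\alpha(z-L)}$ on $(0,L)$. Decompose $\langle g,\mathbf w_n\rangle$ into martingale increments over the generations. Different parents reproduce independently, so (3.1) and (5.3) give
$$\operatorname{Var}\langle g,\mathbf w_n\rangle\le CQ^2\sum_{m<n}a_mh_{n-1-m}^2.\tag{5.4}$$

Since $e^z\bar z\le Ce^{L+\alpha(z-L)}$, Lemma 5.2 allows $h_j=C$ for $g=e^z\bar z$, and $h_j=C\bar ya_j$ for $g=g_y$. Consequently
$$\|\langle e^z\bar z,\mathbf w_n\rangle\|_2\le CQ\quad(n_1\le n\le L^3),\qquad\|W_n(y)\|_2\le CQL\quad(n\le L^3).\tag{5.5}$$

Now let $y\le L/2$ and $j\le L^{3/2}$, and put $\theta=L^{-3/4}$. Then $g_y\le Ce^{\theta y}e^{(1-\theta)z}$ and $P^je^{(1-\theta)z}\le Ce^{(1-\theta)z}$. So for these $j$ we may take $h_j=Ce^{-L^{1/4}/2}$.

With this improvement, $\sum_{j\le L^3}h_j^2\le C\bar y^2L^{-3}$. Let $n\ge n_1$. In (5.4) we have $h_{n-1-m}\le C\bar yL^{-3}$ when $m\le n/2$, and $a_m\le CL^{-3}$ when $m>n/2$. Therefore
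$$\|W_n(y)\|_2\le CQ\,\bar y\,L^{-3}\qquad(n_1\le n\le L^3,\ y\le L/2).\tag{5.6}$$

Next use $\langle e^{\alpha z},\mathbf w_n\rangle\le\sum_ye^{-(1-\alpha)y}W_n(y)$. For $n\le n_1$, only the terms with $y\ge b-1$ occur. By (5.5) and (5.6), for every $n\le L^3$,
$$\|\langle e^{\alpha z},\mathbf w_n\rangle\|_2\le CQL^{-3}\le CK .$$
By (S2), the total discarded weight $\mathcal D:=\sum_{n<T}\langle e^{2\alpha z},\mathbf d_n\rangle$ thus satisfies
$$\mathbb E\mathcal D\le CKT\le C\delta Q.\tag{5.7}$$

*Step 4: a stage is long with positive probability.* Put $U_n:=\langle F_{I_n},\mathbf y_n\rangle$. We have $F_{I_n}1_{I_n}\le Ce^{2\alpha z}$, and $F_{(0,L)}\ge(1-C/L)F_{(b,L)}$ on $(b,L)$. Lemma 5.1(ii) gives
$$\mathbb E[U_{n+1}\mid\mathcal F_n]\ge\kappa_nU_n-L^{-9}\langle e^z,\mathbf w_n\rangle-C\,\mathbb E[\langle e^{2\alpha z},\mathbf d_n\rangle\mid\mathcal F_n].$$
Here $\kappa_n=1-CL^{-8/3}$ for $n<n_1$, $\kappa_{n_1}=1-C/L$, and $\kappa_n=1-CL^{-3}$ for $n>n_1$.

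Let $\tau'$ be the first time at which $U_n<U_0/4$, capped at $T$. Optional stopping, (5.3) and (5.7) give $\mathbb EU_{\tau'}\ge(1-C\delta-o(1))U_0$. Fix $\delta$ so that this is at least $U_0/2$.

On the complement of $\mathcal E:=\{U_n\ge U_0/4\text{ for all }n\le T\}$ we have $U_{\tau'}<U_0/4$. Hence $\mathbb E[U_T;\mathcal E]\ge U_0/4$. By (5.5) and the Cauchy–Schwarz inequality, $\mathbb P(\mathcal E)\ge c$.

For $n>n_1$, (5.6) shows that the contribution to $U_n$ of the points below $2b$ has $L^2$ norm at most $CQb^3L^{-3}=CQL^{-2}$. By Chebyshev's inequality and a union bound, it is at most $Q/16$ at all these times, outside an event of probability $C/L$.

All other points, and all points at times $n\le n_1$, satisfy $F_{I_n}(z)\le CG(z+1)$. By (5.2), there is therefore a constant $a_*$ such that $R(\mathbf y_0)\ge-a_*$ and
$$\mathbb P\big(R(\mathbf y_n)\ge-a_*\text{ for all }n\le T\big)\ge c.\tag{5.8}$$

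End the stage at the first time $\tau$ with $R(\mathbf y_\tau)<-a_*$, capped at $T$. Start the next stage from the nonempty configuration $\mathbf y'_{\tau-1}$.

*Step 5: the cost of a stage.* Let $\Delta:=\max(0,-R(\mathbf y'_{\tau-1}))$. We claim that $\mathbb E\Delta^2\le C$.

For $n<\tau$, give each $z\in\mathbf y_n$ the weight $G(z+a_*)\le CQe^{\alpha(z-L)}$. These weights sum to at least $Q$. Call a point $k$-bad if all its free children are displaced by less than $-k$. These events are independent, with probability $p_k\le Ce^{-\eta k}$.

Suppose $p_k\le1/4$. By Chebyshev's inequality, the conditional probability that the $k$-bad points carry more than half of the weight is at most $Cp_k\langle e^{2\alpha(z-L)},\mathbf y_n\rangle$. By (5.3), the probability that this happens for some $n<\tau$ is at most $Ce^{-\eta k}$.

For $k\le L^{1/4}$ we have $G(z+a_*+k)\le e^{-\eta b/4}e^{2\alpha z}$ for all $z$, because $G$ vanishes below $b$. By (5.7), the discarded children carry at most $Q/4$ of this weight, outside an event of probability $Ce^{-\eta b/4}$.

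Outside these two events, $\langle G(\cdot+a_*+k),\mathbf y'_{\tau-1}\rangle\ge Q/4$. So (5.2) gives
$$\mathbb P(\Delta>k+C)\le Ce^{-\eta k}\qquad(0\le k\le L^{1/4}).$$
Also $\max\mathbf y_{\tau-1}>0$. Hence (S3) and a union bound give $\mathbb P(\Delta>L+k)\le CL^3e^{-\eta k}$ for all $k\ge0$. These two tail bounds prove the claim.

*Step 6: conclusion.* Conditionally on the past, each stage has duration $\tau\le T$ with $\mathbb E\tau\ge cL^3$, by (5.8), and cost $\Delta$ with $\mathbb E\Delta^2\le C$. By the strong law for martingale differences, the cost per unit time is asymptotically at most $CL^{-3}$. During a stage the frame moves at velocity $-\varepsilon$, and some point lies to the right of its origin. This proves the proposition. $\square$

**Proof of Proposition 4.2.** Take $I=(0,L)$. We have $e^{-z}\tilde F_I\ge d_I/2-2$ on $I$, and $e^{-z}\tilde F_I$ has a bounded derivative there. So for a large constant $D$,
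$$|\tilde F_I'/\tilde F_I-1|\le\eta\qquad\text{on }[D,L-D].$$
Let $\Phi=\tilde F_I$ on this interval. Extend $\Phi$ continuously, with logarithmic derivative $1-\eta$ on the left and $1+\eta$ on the right. Then (S4) applies to $\Phi$. Moreover $\Phi\asymp e^z\bar z$ on $[0,L]$, and $\Phi\asymp E_\eta$ outside $[D,L-D]$.

By Lemma 5.1(i) and (iii), there is $B\ge D$ such that $P\Phi\le\kappa_I\Phi$ on $[B,L-B]$. For $z\le B$ we have $P\Phi(z)\le P\Phi(B)\le C$. Thus
$$P\Phi\le(1+CL^{-3})\Phi+C\qquad\text{on }(-\infty,L-B].\tag{5.9}$$
Put $Q_+:=\Phi(L-B)$, so that $Q_+\asymp KL^3$.

We again use stages, this time without altering the chain. At the start of a stage, place the frame so that $U_0=Q_+/2$, where $U_n:=\langle\Phi,\mathbf z_n\rangle$ in frame coordinates. End the stage at the first time $\tau$ with
$$U_\tau\notin(e^{-32}Q_+/2,\ Q_+),$$
capped at $T=\lfloor\delta L^3\rfloor$. Before $\tau$, all points lie below $L-B$. By (S4),
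$$\ell_n:=\langle P\Phi,\mathbf z_n\rangle-\mathbb E[U_{n+1}\mid\mathcal F_n]\ge0 .$$
There are at most $K$ points, so (5.9) gives, for a small fixed $\delta$,
$$\mathbb E\Big[U_\tau+\sum_{n<\tau}\ell_n\Big]\le Q_+/2+CKT\le\tfrac34Q_+.\tag{5.10}$$

The logarithmic derivative of $\Phi$ lies in $[1/2,3/2]$. So the shift of the frame at the end of the stage is at most $2\log_+(2U_\tau/Q_+)$, and it is at most $-16$ if the lower threshold was reached. In all cases it is at most $Y+16\cdot1_{\{\tau=T\}}$, where
$$Y:=2\log_+(2U_\tau/Q_+)-16\cdot1_{\{U_\tau<Q_+\}}.$$
By (5.10), $\mathbb EY\le3-4=-1$ and $\mathbb EY^2\le C$.

Let $\nu_n$ be the number of stages completed by time $n$. At most $n/T$ of them have length $T$. The strong law for martingale differences gives, almost surely and in the original coordinates,
$$\max\mathbf z_n\le-\varepsilon n-\nu_n+16n/T+o(n).\tag{5.11}$$
This proves the proposition. $\square$

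**Proof of Proposition 4.3.** We keep the stages of the last proof, and let $r_n$ be the origin of the frame at time $n$. Both $\mathbf z_n$ and its successor $\mathbf z_n'$ are measured in the moving frame of the stage containing $n$.

*Step 1: time averages.* Comparing (5.11) with Proposition 4.1 gives $\limsup\nu_n/n\le CL^{-3}$ almost surely. Since $\nu_n\le n$, the same bound holds for $\mathbb E\nu_n/n$. So if the conditional mean of the sum of $Y_n\ge0$ over each stage is at most $a$, then $\overline E[Y_n]\le CaL^{-3}$. In particular, (5.10) gives $\overline E[\ell_n]\le CK$.

Put $\|f\|:=\sup(|f|+|f'|)/\Phi$. If $\|f\|$ is smaller than a suitable constant, then (S4) applies to both $\Phi+f$ and $\Phi-f$. By linearity, for every $f$ with $\|f\|<\infty$,
$$\big|\mathbb E[\langle f,\mathbf z_n'\rangle\mid\mathcal F_n]-\langle Pf,\mathbf z_n\rangle\big|\le C\|f\|\,\ell_n.\tag{5.12}$$

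Suppose that $f,g\ge0$ and $Pf\ge f+g$. Summing (5.12) over a stage and using (5.10), we obtain $\overline E\langle g,\mathbf z_n\rangle\le C\|f\|K$. We use two choices of $f$.

- Take $f=e^{z+\eta(z-L)}$. Then $\|f\|\le C$, and $g=cf$ is allowed.
- Take $f=e^z\psi(z-y)$, with $\psi(v)=\sqrt{1+v^2}-v$ and $y\ge0$. Then $\|f\|\le C(1+y)$. Since $\psi$ is strictly convex and $|\psi'|\le\psi$, (5.1) and Jensen's inequality allow $g=cg_y$.

This gives
$$\overline E\langle e^{2\alpha(z-L)},\mathbf z_n\rangle\le CL^{-3},\qquad\overline E\langle g_y,\mathbf z_n\rangle\le C(1+y)K.\tag{5.13}$$
In particular $\overline E\langle1+e^z,\mathbf z_n\rangle\le CKL^2$.

*Step 2: reduction.* Put $J:=\lceil L^2\log L\rceil$, and let $\mathcal G_n$ be the event that $n-J$ and $n$ belong to the same stage. Then $\overline E[1_{\mathcal G_n^c}]\le CJL^{-3}\to0$. Let
$$\tilde c_n:=2\pi^2e^{-L}U_{n-J}\in[c,C],$$
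with any fixed positive value for $n<J$. We shall prove that every real Schwartz function $\varphi$ satisfies
$$\limsup_K\overline E\Big[\Big|\frac1K\langle e^z\varphi(z-y),\mathbf z_n\rangle-\tilde c_ny\int\varphi\Big|\,1_{\mathcal G_n}\Big]=o(y).\tag{5.14}$$
The proposition follows with $\varphi(v)=e^{-v}(1-\exp(-e^{v/\gamma}))$ and $c_n=\tilde c_n\int\varphi$. This $\varphi$ is a Schwartz function because $\gamma<1$.

By (5.13), changing $\varphi$ by at most $\theta(1+v^2)^{-2}$ changes the left side of (5.14) by at most $C\theta y$. We may therefore assume that $\hat\varphi(k)=\int e^{-ikv}\varphi(v)\,dv$ has compact support. Constants may now depend on $\varphi$. We fix $y\ge2$ and let $K\to\infty$.

Define
$$\varphi_0(z):=\sum_{m\in\mathbb Z}\big[\varphi(z-y+2mL)-\varphi(z+y+2mL)\big].$$
By (5.13), replacing $\varphi(z-y)$ by $\varphi_0(z)$ in (5.14) produces an error of at most $C+o(1)$.

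*Step 3: evolution of the test function.* Put $f_j:=P^j(e^z\varphi_0)=:e^z\varphi_j$. Poisson summation gives
$$\varphi_j(z)=\frac2L\sum_{k\in(\pi/L)\mathbb N}\sin(ky)\operatorname{Im}\big[\hat\varphi(k)\Psi(k)^je^{ikz}\big],\qquad\Psi(k):=e^{\Lambda(1+ik)+\varepsilon(1+ik)}.$$
The nonarithmetic assumption gives $\operatorname{Re}\Lambda(1+ik)<0$ for $k\ne0$. Together with Taylor's formula, this yields, for the frequencies in the support of $\hat\varphi$,
$$|\Psi(\pi/L)|=1+O(L^{-4}),\qquad|\Psi(k)|\le e^{-ck^2}\ \ (k\ge2\pi/L),\qquad\arg\Psi(k)=O(k^3).$$

Also $\operatorname{Im}\hat\varphi(k)=O(k)$ and $|\sin kz|\le k\,|d_{(0,L)}(z)|$. So the term of frequency $k$, and its derivative in $z$, are bounded by
$$CL^{-1}k\min(1,ky)(1+jk^2)|\Psi(k)|^j\,\big(1+|d_{(0,L)}(z)|\big).$$
We have $e^z(1+|d_{(0,L)}|)\le C\Phi$ on $\mathbb R$. Summing over $k$, and treating $k=\pi/L$ separately, we get for $j\le J$
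$$\|f_j\|\le C\min\big((1+j)^{-1},\,y(1+j)^{-3/2}\big)+CyL^{-3}\log L.\tag{5.15}$$
Hence $\sum_{j<J}\|f_j\|\le C\log y+o(1)$.

At $j=J$, the frequencies $k\ge2\pi/L$ contribute $O(yL^{-3-c}\Phi)$ to $f_J$. The first frequency contributes
$$2\pi^2yL^{-3}e^z\Big(\hat\varphi(0)\frac L\pi\sin\frac{\pi z}L+O_y(\log L)\Big).$$
For $z\le L$, the function $e^z\frac L\pi\sin\frac{\pi z}L$ differs from $\Phi$ by at most $C(1+e^z)$. Using $KL^3=e^L$ and the bound following (5.13), we obtain
$$\overline E\big|K^{-1}\langle f_J,\mathbf z_{n-J}\rangle-\tilde c_ny\,\hat\varphi(0)\big|\to0.\tag{5.16}$$

*Step 4: the error terms.* On $\mathcal G_n$, with $m=n-1-j$,
$$\langle f_0,\mathbf z_n\rangle-\langle f_J,\mathbf z_{n-J}\rangle=\sum_{j<J}\big(\langle f_j,\mathbf z_m'\rangle-\langle Pf_j,\mathbf z_m\rangle\big).$$
Multiply each summand by the indicator that $m$ belongs to the stage of $n-J$. This indicator is $\mathcal F_m$-measurable and equals one on $\mathcal G_n$. By (5.12), the conditional means contribute at most $CK\sum_j\|f_j\|$ in $\overline E$.

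It remains to bound the martingale differences. Using a fixed smooth cutoff, write $f_j=f_j^-+f_j^+$, where $f_j^-$ is supported in $z\le L+1$ and $f_j^+$ in $z\ge L$.

We have $|f_j^+|\le C\|f_j\|e^{z+\eta(z-L)}$. By (S4) and (5.13), the martingale differences of the $f_j^+$ also contribute at most $CK\sum_j\|f_j\|$.

Since $\alpha\le1-\eta$, we have
$$|f_j^-|+|(f_j^-)'|\le h_je^{L+\alpha(z-L)}\qquad\text{with }h_j=C\|f_j\| .$$
For $j\le L^{8/5}$ we can take $h_j=C_yL^{-6}$ instead. Indeed, $\mathbb P(|S_j|>L/8)\le Ce^{-cL^{2/5}}$, so (5.1) and the decay of $\varphi$ give $|\varphi_j|+|\varphi_j'|\le C_yL^{-6}$ on $[L/2,L+1]$. For $z\le L/2$, the functions $\varphi_j$ and $\varphi_j'$ are bounded, and $e^z\le e^{-\eta L/2}e^{L+\alpha(z-L)}$.

By (5.15), it follows that $\sum_{j<J}h_j^2\le C_yL^{-16/5}$. Now use orthogonality, Lemma 3.2(ii) and (5.13). The sum of the martingale differences of the $f_j^-$, divided by $K$, has time-averaged second moment at most
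$$CK^{-2}e^{2L}L^{-3}\sum_{j<J}h_j^2\le C_yL^{-1/5}\to0 .$$

Together with (5.16), these estimates bound the left side of (5.14) by $C\log y$. $\square$

### 5.3. Proofs of Section 2

**Proof of Theorem 2.1.** The process $\Sigma_t:=e^{-\mu(1)t}\sum_ix_i(t)$ is a positive martingale, so $\lambda_K\le\mu(1)$.

Suppose $\mu'(1)\ge0$. The maximum of the chain (3.2) has speed $\gamma(\lambda_K-\mu(\gamma))$, and $\sigma^2=\gamma^2\mathcal S''(\gamma)$. Assertions (i) and (ii) follow from Propositions 3.1, 4.1 and 4.2.

For (iii), normalize $\Sigma_0=1$, and put
$$m(t):=\mathbb E\Sigma_t^q,\qquad v(t):=e^{-q\mu(1)t}\,\mathbb E\sum_ix_i(t)^q .$$
We use three elementary inequalities, valid for nonnegative $a_l$, $a$ and $a+h$:
$$\Big(\sum_la_l\Big)^q\le\sum_{l,l'}a_la_{l'}^{q-1},\qquad\sum_ix_i^{q-1}\le K^{2-q}\Big(\sum_ix_i\Big)^{q-1},$$
$$(a+h)^q\le a^q+qa^{q-1}h+C|h|^q .$$
Since $\mathcal S(q)<q\mu(1)$, applying the generator gives
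$$v'\le-cv+CK^{1-q}m,\qquad m'\le Cv .$$
Apply Gronwall's lemma to $m+C'v$ with $C'$ large. With $T:=K^{q-1}$, this gives $m\le C$ on $[0,T]$, and then $\int_0^Tv\le C$.

End a stage at the first time $\tau$ with $\Sigma_\tau\le1/2$, capped at $T$, and then renormalize. Optional stopping and Hölder's inequality give $\mathbb P(\tau=T)\ge c$.

If $\Sigma_\tau<e^{-k}$ with $k\ge2$, then the last collision involved more than half of the total mass, and its matrix had a column sum smaller than $2e^{-k}$. Collisions involving half of the mass occur at rate at most $C\sum_i(x_i/\sum_lx_l)^q$. The integral of this rate over the stage has mean at most $C\int_0^Tv\le C$. By (H), it follows that $\mathbb P(\Sigma_\tau<e^{-k})\le Ce^{-ck}$.

The argument of Step 6 in the proof of Proposition 4.1 now gives $\lambda_K\ge\mu(1)-C/T$. We also obtain
$$\limsup_{t\to\infty}\frac1t\int_0^t\mathbb E\,\frac1K\sum_i\Big(\frac{Kx_i(s)}{\sum_lx_l(s)}\Big)^q\,ds\le C.\tag{5.17}$$
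$\square$

**Proof of Theorem 2.2.** Replace each displacement $\chi$ by $\theta_*\chi-\Lambda(\theta_*)$. Then (3.1) holds for small $\eta$, with $\sigma^2=\theta_*^2\Lambda''(\theta_*)$. Apply Propositions 3.1(i), 4.1 and 4.2, and expand $L^{-2}$. $\square$

**Proof of Theorem 2.3.** Start the chain from $x(s)$, with $s$ independent and uniform on $[0,1]$. This turns the time integral into the average $\overline E$.

Suppose first that $\gamma<1$. Fix an integer $t$, and rescale the states at time $n$ to $e^{(z-r_n)/\gamma}$. Let them evolve for a further time $t$, and multiply them by $e^{-\mu(\gamma)t}$. By Lemma 3.2(i) and (2.1), the resulting empirical Laplace transform at $\xi=e^{-y/\gamma}$ is within $C_tK^{-1/2}$, in $L^2$, of
$$\mathbb E_\zeta\prod_j\big(1-u_n(y-\zeta_j(t))\big).$$
Here $\mathbb E_\zeta$ averages over an independent tree.

Fix the tree, and put $v_j:=c_n(y-\zeta_j(t))e^{\zeta_j(t)-y}$. Almost surely, as $t\to\infty$ and uniformly for $c_n\in[c,C]$,
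$$\min_j(y-\zeta_j(t))\to\infty,\qquad\max_jv_j\to0,\qquad\sum_jv_j\to c_ne^{-y}Z .$$
For large $t$,
$$\Big|\prod_j\big(1-u_n(y-\zeta_j)\big)-e^{-\sum_jv_j}\Big|\le\sum_j|u_n(y-\zeta_j)-v_j|+\sum_jv_j^2 .$$
Apply Proposition 4.3 to each of the finitely many terms. Since the left side is bounded, Fatou's lemma allows us to integrate over the tree. We obtain, for every $\xi>0$,
$$\lim_{t\to\infty}\limsup_{K\to\infty}\overline E\,\Big|\mathbb E_\zeta\prod_j\big(1-u_n(y-\zeta_j(t))\big)-\mathbb E_\zeta e^{-c_n\xi^\gamma Z}\Big|=0.\tag{5.18}$$

Now suppose that $\mu'(1)<0$, and choose $q$ as in Theorem 2.1(iii). Rescale the states at time $n$ to have empirical mean one, and let $M_q$ be their empirical $q$th moment. Their Laplace transform differs from $e^{-\xi}$ by at most $CM_q\xi^q$.

By (2.1), the transform evolved for a time $t$ and rescaled by $e^{-\mu(1)t}$ differs from $\mathbb E\exp(-\xi\sum_je^{\zeta_j(t)})$ by at most
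$$CM_q\xi^qe^{-q(\mu(1)-\mu(q))t}.$$
With (5.17) and Lemma 3.2(i), this gives the analogue of (5.18), with $c_n=1$.

In both cases, the functions $\xi\mapsto\mathbb Ee^{-a\xi^\gamma Z}$, with $a\in[c,C]$, form a compact family of dilations of $w$. Each decreases continuously and strictly from $1$ to $0$. The empirical transforms are also decreasing. So closeness on a sufficiently fine finite grid implies uniform closeness, and also closeness of the points at which the transforms equal $1/2$.

Normalizing by $m_{n+t}$ therefore removes the factor $c_n$. Finally, $\overline E$ is invariant under the shift $n\mapsto n+t$, so letting $t\to\infty$ completes the proof. $\square$
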